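# A Countably Compact Extension of $\mathcal L(Q_1)$ with Interpolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that after the Lévy collapse of a measurable cardinal to $\aleph_1$ there is a logic which extends $\mathcal L(Q_1)$, is countably compact and recursively axiomatizable, and satisfies Craig's interpolation theorem. So a positive answer to Feferman's question is consistent. We also get the corresponding logic for $Q_\kappa$, $\kappa$ measurable.

## §0 Introduction

Keisler [Ke] proved that $\mathcal L(Q_1)$, first order logic with "there are uncountably many", is countably compact and axiomatizable. It lacks interpolation, and Feferman asked whether some countably compact extension of it has interpolation (see [HoSh], [BF]). Stationary logic [BKM] does not [MaSh], and the Magidor–Malitz logic [MM] does not [Ba].

There are partial positive results. Cofinality logic has interpolants in stationary logic [Sh 199], and $\mathcal L(Q_1)$ consistently has the weak Beth property [MeSh]. The closest is due to Hodges and Shelah [HoSh]. They found a logic as required with $Q_\kappa$ ("there are at least $\kappa$") in place of $Q_1$, when $\kappa$ is strongly compact and there is a strongly compact cardinal above it. As far as we know, the question for $Q_1$ has remained open.

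**0.1 Theorem.** *Let $\kappa$ be measurable and let $G\subseteq \mathrm{Lévy}(\aleph_0,<\kappa)$ be generic over $V$. In $V[G]$ there is a regular logic $\mathcal L$ extending $\mathcal L(Q_1)$ such that:*

1. *every countable, finitely satisfiable set of sentences has a model of power $\le\aleph_1$;*
2. *if $\varphi\models\psi$, then $\varphi\models\chi\models\psi$ for some sentence $\chi$ of $\mathcal L$ in the common vocabulary;*
3. *in a recursive vocabulary, the set of sentences is recursive and the set of valid sentences is recursively enumerable.*

*Proof.* See 3.4 and 5.2 (regularity and $Q_1$), 4.4 (clauses 1 and 3) and 5.1 (clause 2).

This is a consistency result: we do not decide whether ZFC proves that such a logic exists. Without forcing, the proof gives the case of $Q_\kappa$ from a single measurable cardinal (5.3).

One ingredient, absorption by the Lévy collapse, comes from Shelah's paper on Hanf numbers [Sh 211], although we use none of its theorems. Two devices there keep a strong logic under control. First, any suitable forcing that adds a model of a sentence is absorbed by a Lévy collapse, so the model exists in one final universe (2.3 and 2.4 there). Second, the generic object is coded so that the logic can read it back from the model (2.5 and 4.1 there). Here each consistent theory has a countable blueprint. The blueprint gives a forcing that adds a model, and this forcing is the Lévy collapse in disguise. The logic then reads the theory of the blueprint back from the model, which resembles the second device.

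The difficulty is that the logic, when it reads the model, sees a stretched copy of the blueprint. We stretch every structure generically in advance, so that further stretching is absorbed (2.2). This is the main new point.

The blueprints are those of Ehrenfeucht and Mostowski, combined with Gaifman's iterated ultrapowers. Our scales are a variant of Girard's flowers [Gi] without well-foundedness. The filter in §3 is the one used in [JMMP], and the signs in 3.3 and 5.1 follow Lyndon [Ly].

**Notation.** $[I]^n$ is the set of increasing $n$-tuples from a linear order $I$. Products of orders are lexicographic, with the first coordinate dominant. $\mathrm{Aut}$ is the automorphism group of $(\mathbb Q,<)$, and $\mathrm{Aut}_u$ is the pointwise stabilizer of a finite set $u$. We use Mostowski's lemma [J2, §4.5]: an object fixed by $\mathrm{Aut}_u$ and by $\mathrm{Aut}_v$ is fixed by $\mathrm{Aut}_{u\cap v}$. Fix a normal measure $\mu$ on $\kappa$. Stronger conditions are smaller.

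**Notation on logics.** A logic is *regular* if it contains the atomic sentences and is closed under Boolean operations, existential quantification, relativization and substitution [BF, Ch. II]. Constants and functions are identified with their graphs. We treat one-sorted structures; for several sorts see 5.4.

## §1 Preliminaries

**1.1 Definition.**

(1) A *diagram* $X$ consists of structures $X_n$ ($n<\omega$) of one vocabulary, together with embeddings $X_e:X_m\to X_n$ for the increasing maps $e:m\to n$, respecting identities and composition. We call the $X_e$ *shifts*. We regard $X$ as a many-sorted first order structure, with $X_n$ as sort $n$ and with function symbols for the shifts.

(2) For a linear order $I$, $X[I]$ is the direct limit of copies of $X_{|u|}$ over the finite $u\subseteq I$. Its elements are written $x(\bar\imath)$, with $x\in X_n$ and $\bar\imath\in[I]^n$. An atomic statement about such elements depends only on the $x$'s and on the order type of the indices.

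(3) If $\Gamma$ is a diagram of (possibly empty) linear orders, let $(X\circ\Gamma)_n=X[\Gamma_n]$. Then $(X\circ\Gamma)[I]=X[\Gamma[I]]$. The operation $\circ$ is associative, and an embedding of either factor induces an embedding of the composite.

**1.2 Definition.** A *scale* $\Gamma$ is a set of symbols of finite arities, together with an $\mathrm{Aut}$-invariant linear order on the set $\Gamma[\mathbb Q]$ of terms $t(\bar\imath)$, $\bar\imath$ increasing. We require that a term of lower level is smaller. Here the *level* of $t(\bar\imath)$ is the last entry of $\bar\imath$, or $-\infty$ if $t$ is a constant.

Comparing terms by the order type of their indices defines $\Gamma[I]$ for every $I$, so a scale is a diagram of linear orders. It is *finite* if it has finitely many symbols, and *ample* if it is finite and has a unary symbol.

An *embedding* of scales is an injection of symbols preserving arities and the order of terms. Every $\mathrm{Aut}$-equivariant order embedding $\Gamma[\mathbb Q]\to\Delta[\mathbb Q]$ comes from one, since it preserves stabilizers.

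If $\Gamma,\Delta$ are scales, so is $\Gamma\circ\Delta$. Its $n$-ary symbols are the elements of $\Gamma[\Delta_n]$ in which all $n$ indices occur. It is finite if $\Gamma$ and $\Delta$ are. We use the scales
$$\mathrm{Id}[I]=I,\qquad E_r[I]=\{c_1<\dots<c_r\}+I\times\{-r,\dots,r\}.$$
Identifying $I$ with $I\times\{0\}$, we have $\Gamma\subseteq\Gamma\circ E_r$. For ample $\Gamma$ with largest arity $r$, put $\Gamma^+=\Gamma\circ E_{r+1}$.

**1.3 Fact.**

1. *Finite scales have the amalgamation property.*
2. *There is a countable scale $\Lambda$ without constants such that, for finite scales $P\subseteq P'$ without constants, every embedding $P\to\Lambda$ extends to $P'$, and any two embeddings $P\to\Lambda$ differ by an automorphism of $\Lambda$.*
3. *The scale $\Lambda^c$ given by $\Lambda^c[I]=\mathbb Q+\Lambda[I]$ has the same two properties for all finite scales.*

*Proof.* To amalgamate $F_1,F_2$ over $F$, compare terms first by level. For new terms $x$ of $F_1$ and $y$ of $F_2$ on the same level, put $y<x$ iff $y<z<x$ for some term $z$ of $F$. On each level this is the usual amalgam of linear orders, and it is invariant.

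A finite scale is determined by finitely many comparisons, so there are countably many of them. Let $\Lambda$ be the Fraïssé limit of those without constants. Clause (3) holds because a scale is the ordered sum of its constants and the rest. $\square_{1.3}$

Fix $\Lambda\in V$. Let $\mu^n$ be the ultrafilter on $[\kappa]^n$ generated by the sets $[C]^n$, $C\in\mu$. For a structure $Z$, the ultrapowers of $Z$ by the $\mu^n$ form a diagram $U(Z)$, with shifts induced by projections. Let $K=U(\kappa,<)$, so $K_0=\kappa$.

**1.4 Fact.**

1. *$K$ is a scale with a unary symbol.*
2. *If $B$ is a diagram of power $<\kappa$, then $U(B[\kappa])\cong B\circ K$.*
3. *$U(Z)\circ\Lambda\prec U(Z)\circ\Lambda^c$.*

*Proof.* (1) Take as $n$-ary symbols the elements of $K_n$ that are not shifts of elements of lower sort. The class of the identity function is a unary symbol. Every element of $K[\mathbb Q]$ has the form $t(\bar\imath)$ with $t$ a symbol.

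To see that this form is unique, suppose $t(\bar\imath)=t'(\bar\jmath)$ and some $i_l$ is not in $\bar\jmath$. Moving $i_l$ slightly does not change the value. So on some $[C]^n$, $C\in\mu$, the function $t$ is independent of that coordinate, which is impossible for a symbol.

If $t'(\bar\jmath)\le t(\bar\imath)$ and $t'(\bar\jmath)$ has the higher level, then $t'$ is almost always bounded in its last coordinate. By $\kappa$-completeness it is independent of that coordinate, which is again impossible.

(2) By $\kappa$-completeness, a function $[\kappa]^n\to B[\kappa]$ has almost everywhere the form $\bar\alpha\mapsto b(\beta_1(\bar\alpha),\dots,\beta_k(\bar\alpha))$ for a fixed $b$. Send its class to $b([\beta_1],\dots,[\beta_k])$.

(3) For finite $c\subseteq\mathbb Q$ and finite $J$, Fubini's theorem identifies $U(Z)[c+J]$ with the $\mu^{|c|}$-ultrapower of $U(Z)[J]$. By countable completeness the same holds for $J=\Lambda_n$. So $U(Z)\circ\Lambda^c$ is a directed union, along elementary embeddings, of ultrapowers of $U(Z)\circ\Lambda$. $\square_{1.4}$

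## §2 Absorbing extensions of scales

**2.1 Claim.** *Let $F$ be a finite scale with arities $\le s$. Let $C$ be a nonempty proper initial segment of $F[\mathbb Q]$ fixed by $\mathrm{Aut}_u$. Then $C=\{x\in F[\mathbb Q]:x\le z\}$ for some $z\in F[E_s[u]]$.*

*Proof.* Take an ultrafilter on $C$ containing its nonempty final segments. It concentrates on one symbol $t$. The limit of the index tuples is a tuple $\bar w$ in an ultrapower of $\mathbb Q$, and $C=\{x\in F[\mathbb Q]:x\le t(\bar w)\}$.

An entry of $\bar w$ outside $u$ lies in one of the open intervals determined by $u$. Call it *low* if it is below all rationals of that interval, and *high* otherwise. Form $\bar w'$ by the following replacements, preserving the order of the entries:

- Low entries go to points $(q,k)$, $k>0$, where $q\in u$ is the left endpoint. In the first interval they go to constants of $E_s$.
- High entries go to points $(q,k)$, $k<0$, where $q\in u$ is the right endpoint. In the last interval they go to new points above everything.

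Given $x\in F[\mathbb Q]$, choose $g\in\mathrm{Aut}_u$ which, in each interval, moves the indices of $x$ below the high entries. Then $gx$ stands to $\bar w$ as $x$ stands to $\bar w'$. Hence
$$x\le t(\bar w')\iff gx\le t(\bar w)\iff gx\in C\iff x\in C.$$
A high entry in the last interval would give $t(\bar w')$ a level above $\mathbb Q$, and then $C=F[\mathbb Q]$. So there is none, and $z=t(\bar w')$ is as required. $\square_{2.1}$

In the next lemma it is essential that $\Gamma^+$ does not depend on $F$ or $F'$.

**2.2 Lemma.** *Let $\Gamma$ be ample, and let $F\subseteq F'$ be finite scales with $F\subseteq\Lambda\circ\Gamma$. Then the inclusion $F\to\Lambda\circ\Gamma^+$ extends to an embedding of $F'$.*

*Proof.* Let $a$ be a unary symbol of $\Gamma$ and $r$ its largest arity. Choose a finite $P\subseteq\Lambda$, with a unary symbol $b$, such that $F\subseteq P\circ\Gamma$. By amalgamation we may assume $F=P\circ\Gamma$. Put
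$$J=\Gamma[\mathbb Q]\subseteq I=\Gamma^+[\mathbb Q],$$
and identify $I$ with $I\times\{0\}\subseteq I\times\mathbb Z$.

For $y\in F'[\mathbb Q]\setminus F[\mathbb Q]$ let $C(y)=\{x\in F[\mathbb Q]:x<y\}$. This is a proper initial segment, since $b(a(q))>y$ for large $q$. For such a segment $C$, let $u$ be the least finite set such that $\mathrm{Aut}_u$ fixes $C$. We claim:

$(*)$ there is $z_C\in P[\,\Gamma[E_r[u]]\times\mathbb Z\,]$ with $C=\{x\in P[J]:x\le z_C\}$.

If $C$ is empty, take $z_C=b((\gamma,-1))$, where $\gamma$ is the least element of $\Gamma[E_r[\emptyset]]$. This works because $(\gamma,-1)$ is below $J$ and $P$ has no constants.

Otherwise 2.1 gives an element $t(\gamma_1,\dots,\gamma_m)$ defining $C$, with $t$ a symbol of $P$ and $\gamma_l\in\Gamma[E_s[u]]$ for some large $s$. Each $\gamma_l$ has at most $r$ indices. So there is $\gamma'_l\in\Gamma[E_r[u]]$ which compares with every member of $J$ as $\gamma_l$ does. Use the same $\gamma'_l$ for those $\gamma_l$ that lie in the same gap of $J$. Let $\delta_l=(\gamma_l,0)$ if $\gamma_l\in J$, and $\delta_l=(\gamma'_l,l)$ otherwise. Then $\bar\delta$ and $\bar\gamma$ have the same order type over $J$, so $z_C=t(\bar\delta)$ satisfies $(*)$.

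An automorphism fixing $C$ fixes $u$ pointwise, by the minimality of $u$, and so it fixes $z_C$. Choosing $z_C$ for one segment in each orbit, we can therefore arrange that $z_{gC}=gz_C$ for all $g\in\mathrm{Aut}$.

For a linear order $L$ and $z\in P[L\times\mathbb Z]$, let $\ell(z)\in L$ be the first coordinate of the level of $z$. Let $P'[L]$ consist of the pairs $(z,w)$ where $z\in P[L\times\mathbb Z]$ and either $w=\bullet$, or $w\in F'[L]$ has level $\le\ell(z)$. Order the pairs lexicographically, with $\bullet$ least. Then $P'$ is a scale without constants, in which $(z,w)$ has level $\ell(z)$. It contains $P$ via $x\mapsto(x,\bullet)$.

The map $\alpha(q)=a((q,-r-1))$ is an equivariant order embedding $\mathbb Q\to I$. It induces a map $\alpha:F'[\mathbb Q]\to F'[I]$. Define
$$h(x)=(x,\bullet)\quad(x\in F[\mathbb Q]),\qquad h(y)=(z_{C(y)},\alpha(y))\quad(y\notin F[\mathbb Q]).$$

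We check that $h(y)\in P'[I]$. This is clear if $y$ is a constant, so let $y$ have level $q\in\mathbb Q$. For every $q'<q$ we have $b(a(q'))\in C(y)$, hence $\ell(z_{C(y)})\ge a(q')$. Thus the last index of $\ell(z_{C(y)})$ is some $(q'',k)$ with $q''\ge q$ and $k\ge-r$. It follows that $\ell(z_{C(y)})>\alpha(q)$, and $\alpha(q)$ is the level of $\alpha(y)$.

The map $h$ is equivariant, and by $(*)$ it preserves comparisons of old terms with new ones. Let $y<y'$ be new. If $C(y)=C(y')$, the second coordinates give $h(y)<h(y')$. Otherwise some $x\in F[\mathbb Q]$ satisfies $z_{C(y)}<x\le z_{C(y')}$, with the same conclusion.

So $h$ embeds $F'$ in $P'\circ\Gamma^+$ over $F$. It uses only finitely many symbols of $P'$, and by 1.3(2) these can be embedded in $\Lambda$ over $P$. $\square_{2.2}$

**2.3 Definition.** Let $\varphi$ be a first order formula in the language of diagrams.

(1) Let $X$ be a diagram, $\Psi$ a scale and $\bar x$ a tuple from $X\circ\Psi$. Choose a finite $F\subseteq\Psi$ with $\bar x$ in $X\circ F$, and an embedding $\varepsilon:F\to\Lambda^c$. We write $X\circ\Psi\models^*\varphi(\bar x)$ if $X\circ\Lambda^c\models\varphi(\varepsilon\bar x)$.

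(2) Let $\Gamma$ be ample. For any diagram $B$, sort $n$ of $B\circ\Gamma$ is sort $|\Gamma_n|$ of $B$. The shifts of $B\circ\Gamma$, and the maps induced by embeddings of ample scales, are shifts of $B$. We define a formula $\varphi^\Gamma$ about $B$ by recursion. For atomic $\varphi$ it says that $\varphi$ holds in $B\circ\Gamma$. The translation commutes with connectives, and
$$(\exists y\,\psi)^\Gamma(\bar x)=\exists y\ \psi^{\Gamma^+}(\iota\bar x,y),$$
where $\iota:\Gamma\to\Gamma^+$ is the inclusion.

(3) $B$ is *coherent* if it satisfies $\forall\bar x\,(\varphi^\Gamma(\bar x)\leftrightarrow\varphi^\Delta(\varepsilon\bar x))$ for every $\varphi$ and every embedding $\varepsilon:\Gamma\to\Delta$ of ample scales.

By 1.3(3), the relation $\models^*$ does not depend on the choices made, and it is preserved by embeddings of scales. Also $\models^*\exists y\,\psi(\bar x,y)$ holds iff $X\circ F'\models^*\psi(\bar x,y)$ for some finite $F'\supseteq F$ and some $y$.

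**2.4 Claim.** *$X\circ\Lambda\models\varphi^\Gamma(\bar x)$ iff $X\circ(\Lambda\circ\Gamma)\models^*\varphi(\bar x)$. In particular $X\circ\Lambda$ is coherent.*

*Proof.* Use induction on $\varphi$, for all $\Gamma$ at once. Only the quantifier step needs an argument. A witness on the left lies in $X\circ(\Lambda\circ\Gamma^+)$, and by induction it is a witness on the right. A witness on the right lies in some $X\circ F'$, and 2.2 moves it into $X\circ(\Lambda\circ\Gamma^+)$ without moving $\bar x$. $\square_{2.4}$

**2.5 Conclusion.** *Let $B$ be a coherent diagram of power $<\kappa$, and let $\varphi$ be a sentence. Then $U(B[\kappa])\circ\Lambda\models\varphi$ iff $B\models\varphi^{\mathrm{Id}}$.*

*Proof.* Let $\Theta=K\circ\Lambda^c$. By 1.4 we may replace $U(B[\kappa])\circ\Lambda$ by $B\circ\Theta$.

If $\Gamma\subseteq\Theta$ is ample, then $\Gamma^+$ embeds in $\Theta$ over $\Gamma$. Indeed, $\Gamma\subseteq K\circ P$ for some finite $P\subseteq\Lambda^c$. Then $\Gamma^+\subseteq K\circ(P\circ E_{r+1})$, and $P\circ E_{r+1}$ embeds in $\Lambda^c$ over $P$.

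We show by induction on $\varphi$ that for all ample $\Gamma\subseteq\Theta$ and all $\bar x$ in $B\circ\Gamma$,
$$B\circ\Theta\models\varphi(\bar x)\iff B\models\varphi^\Gamma(\bar x).$$
Let $\varphi=\exists y\,\psi$. If the right side holds, embed $\Gamma^+$ in $\Theta$ over $\Gamma$ and apply the induction hypothesis. If the left side holds, there is a witness $y$ in $B\circ\Delta$ for some ample $\Delta$ with $\Gamma\subseteq\Delta\subseteq\Theta$. Then $B\models\psi^\Delta(\bar x,y)$. Coherence for $\Delta\to\Delta^+$ gives $\varphi^\Delta(\bar x)$, and coherence for $\Gamma\to\Delta$ gives $\varphi^\Gamma(\bar x)$.

Finally, $\Theta$ has a unary symbol, so it contains a copy of $\mathrm{Id}$. $\square_{2.5}$

## §3 The logic

In this section we work in $V[G]$, where $\kappa=\aleph_1$. Let $\mathcal F_n$ be the filter on $[\kappa]^n$ generated by the sets $[C]^n$, $C\in\mu$. The words "almost all", "null" and "positive" refer to these filters.

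**3.1 Fact.**

1. *$\mathcal F_n$ is countably complete.*
2. *A set is null iff its preimage under a projection $[\kappa]^n\to[\kappa]^m$ is null.*
3. *$A\subseteq[\kappa]^{m+n}$ is null iff $\{\bar\beta:\bar\alpha^\frown\bar\beta\in A\}$ is null for almost all $\bar\alpha\in[\kappa]^m$.*

*Proof.* By the $\kappa$-chain condition, any indexed family of members of $\mu$ can be shrunk, termwise, to such a family lying in $V$. Intersections now give (1), and diagonal intersections give (3). For (2), note that a tuple of limit points of $C$ which lie in $C$ can be filled out by members of $C$ in any prescribed pattern. $\square_{3.1}$

**3.2 Definition.** For a $\tau$-structure $M$, let $M_*$ be $M$ with one new point $*$ and a predicate $D$ naming $M$. Let $R(M)_n$ be the set of functions $[\kappa]^n\to M_*$ modulo $\mathcal F_n$. For each quantifier free formula $\theta$ of $\tau\cup\{D\}$ it carries the relation
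$$[\theta(f_1,\dots,f_k)]\iff M_*\models\theta(f_1(\bar\alpha),\dots,f_k(\bar\alpha))\text{ for almost all }\bar\alpha.$$
By 3.1(2), $R(M)$ is a diagram. Let
$$T(M)=R(M)\circ\Lambda .$$

We think of the elements as partial functions into $M$. In any structure with the relations $[\theta]$ we use the following terms.

- $x$ is an *item* if $\neg[\neg Dx]$.
- $x\preceq y$ means $[Dx\to Dy]$, and $x\le y$ means $[Dx\to x=y]$.
- $x$ and $y$ are *compatible* if $\neg[\neg(Dx\wedge Dy)]$.
- $\langle\theta\rangle(x_1,\dots,x_k)$ means $[Dx_1\wedge\dots\wedge Dx_k\to\theta]$, where $\theta$ is a quantifier free $\tau$-formula in some of these variables.

Since $\Lambda$ has no constants, the items of sort $0$ in $T(M)$ are just the elements of $M$.

**3.3 Definition.** The *signed formulas* are the following first order formulas about diagrams. Their variables range over items, and each occurrence of a variable is either *down* or *up*.

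(a) If the $t$'s are shifts of variables to a common sort, then $\langle\theta\rangle(t_1,\dots,t_k)$, $t_1\preceq t_2$ and $t_1\le t_2$ are signed formulas. The occurrence on the right of $\preceq$ or $\le$ is up, and all others are down.

(b) Signed formulas are closed under $\wedge$ and $\neg$. Negation exchanges up and down.

(c) If $\chi$ is signed, then so is "there is an item $x$ such that $\chi$", provided that $x$ has sort $0$ or all free occurrences of $x$ in $\chi$ are down.

The formulas of $\mathcal L(\tau)$ are the signed formulas whose free variables have sort $0$. For $\bar a$ in $M$ we put $M\models\varphi(\bar a)$ iff $T(M)\models\varphi(\bar a)$.

By induction, a true signed formula remains true if we $\le$-decrease an item at its down occurrences, or $\le$-increase an item at its up occurrences.

**3.4 Claim.**

1. *$\mathcal L$ contains first order logic and is closed under Boolean operations, existential quantification and relativization to a predicate.*
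2. *"$P$ is uncountable" is expressible in $\mathcal L$.*
3. *Suppose $Y\subseteq T(M)$ is closed under shifts and is* dense, *that is, every item of $T(M)$ is $\ge$ some item of $Y$. Then $Y$ and $T(M)$ satisfy the same sentences of $\mathcal L$.*

*Proof.* (1) Quantifiers of sort $0$ range over $M$ and are unrestricted. A constant occurs only inside the formulas $\theta$, where it can be replaced by a further argument of sort $0$. To relativize to $P$, restrict every quantifier by $\langle Px\rangle(x)$.

(2) Say that there is an item $x$ of sort $1$ with $\langle Px\rangle(x)$ and $\langle x(0)\ne x(1)\rangle$, where $x(0),x(1)$ are its two shifts to sort $2$. If $P$ is uncountable, an injection $\kappa\to P$, placed at a unary symbol of $\Lambda$, is a witness. If $P$ is countable, an item $x$ with values in $P$ is constant on a positive set. The indices from $\Lambda_2$ used by $x(0)$ all precede those used by $x(1)$. So by 3.1(3), $x(0)$ and $x(1)$ are defined and equal on a positive set.

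(3) By induction, signed formulas with parameters in $Y$ are absolute. A witness of positive sort can be decreased to an item of $Y$, and all items of sort $0$ already lie in $Y$. $\square_{3.4}$

**3.5 Definition.** Let $Y$ be a diagram with the relations $[\theta]$. Its *conditions* are its items of sort $0$, ordered by $\preceq$. For a filter $H$ of conditions, $Y/H$ has the same elements and shifts as $Y$, and
$$Y/H\models[\theta(\bar y)]\iff Y\models[Dp\to\theta(\bar y)]\text{ for some }p\in H.$$
For formulas built from the $[\theta]$, define forcing inside $Y$ as usual:

- $p\Vdash[\theta(\bar y)]$ iff the conditions $q$ with $[Dq\to\theta(\bar y)]$ are dense below $p$;
- $p\Vdash\varphi\wedge\psi$ iff $p$ forces both;
- $p\Vdash\neg\varphi$ iff no $q\preceq p$ forces $\varphi$;
- $p\Vdash\exists y\,\varphi$ iff the conditions that force some $\varphi(y)$ are dense below $p$.

For a sentence $\varphi$, let $\varphi^f$ be the first order sentence "every condition forces $\varphi$". If $Y\models\varphi^f$ and $H$ is generic over a model of ZFC containing $Y$, then $Y/H\models\varphi$ by the truth lemma.

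**3.6 Claim.** *For such a sentence $\varphi$, $T(M)\models\varphi$ iff $R(M)\circ\Lambda^c\models\varphi^f$.*

*Proof.* Finitely many elements of $R(M)\circ\Lambda^c$ involve only a finite set $c$ of constants of $\Lambda^c$, and these precede all other indices. Fixing values $\bar\alpha\in[\kappa]^{|c|}$ for the coordinates in $c$ turns such an element $y$ into an element $y_{\bar\alpha}$ of $T(M)$. By 3.1, the map $\bar\alpha\mapsto y_{\bar\alpha}$ is well defined almost everywhere, and enlarging $c$ does no harm. A condition has a positive subset of $[\kappa]^{|c|}$ as its domain, and every positive set is the domain of a condition.

We show by induction that
$$p\Vdash\varphi(\bar y)\iff T(M)\models\varphi(\bar y_{\bar\alpha})\text{ for almost all }\bar\alpha\in\operatorname{dom}p .$$
The atomic case follows from 3.1(3), and the connectives are immediate. For the quantifier we need that any choice of witnesses on a positive set agrees with some map $\bar\alpha\mapsto y_{\bar\alpha}$ on a positive subset. Since $\Lambda$ is countable, 3.1(1) gives a positive subset on which all the witnesses use the same finite set of indices from $\Lambda$. Representatives of these witnesses combine into one function $y$. $\square_{3.6}$

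**3.7 Definition.** $\Sigma_\tau$ is the first order theory with the following axioms.

(A1) The axioms of diagrams, and coherence.

(A2) In each sort:

- $[\theta_1]\wedge\dots\wedge[\theta_k]\to[\theta]$, whenever $\theta_1,\dots,\theta_k$ imply $\theta$ in all structures $M_*$;
- $\neg[x\neq x]$, $\ [x=y]\to x=y$, and $\exists x\,[Dx]$;
- for all $\bar x,y$ there is a *restriction* $z$ of $y$ to $\theta(\bar x)$, that is, $[(\theta(\bar x)\wedge z=y)\vee(\neg\theta(\bar x)\wedge\neg Dz)]$.

(A3) Regard sort $m$ as part of sort $m+n$ via the inclusion $m\to m+n$. An item $c$ of sort $m$ is a *projection* of an item $b$ of sort $m+n$ if $b\preceq c$ and every item $d\preceq c$ of sort $m$ is compatible with $b$. Every item $b$ has a projection. Moreover, for increasing $e:m\to m'$, the shift by $e$ of a projection of $b$ is a projection of the shift of $b$ by $e+\mathrm{id}_n$.

(A4) Call an item $c$ of sort $2$ *functional* if its shifts $c(0,2)$ and $c(1,2)$ are incompatible. For $i<j<n$, every item of sort $n$ is compatible with $c(i,j)$ for some functional $c$.

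(A5) $\varphi\leftrightarrow(\varphi^f)^{\mathrm{Id}}$, for each sentence $\varphi$ of $\mathcal L(\tau)$.

**3.8 Claim.** *$T(M)\models\Sigma_\tau$ for every $\tau$-structure $M$.*

*Proof.* (A1) follows from 2.4, (A2) is clear, and (A5) follows from 2.4 and 3.6.

For (A3), recall that $\Lambda_m$ is an initial segment of $\Lambda_{m+n}$. Consider the set of values of the coordinates in $\Lambda_m$ over which $\operatorname{dom}b$ has a positive section. By 3.1(3), $c$ is a projection of $b$ iff its domain is almost equal to this set. The shifts in question preserve this description.

For (A4), fix surjections $e_\beta:\omega\to\beta$ for $0<\beta<\kappa$, and a unary symbol $a$ of $\Lambda$. Let $c_k$ be an item, placed at the indices $a(0),a(1)$, with domain $\{(\alpha,\beta):e_\beta(k)=\alpha\}$, whenever this set is positive. Each $c_k$ is functional. These countably many sets cover $[\kappa]^2$, so by 3.1(1) every item is compatible with some $c_k(i,j)$. $\square_{3.8}$

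## §4 Models from the Lévy collapse

Let $B\in V[G]$ be a countable model of $\Sigma_\tau$. It is countable already in some $V[G\restriction\alpha]$, $\alpha<\kappa$. There $\mu$ generates a normal measure which yields the same filters $\mathcal F_n$, and $V[G]$ is again a Lévy collapse extension of that model. So we may assume that $B$ is countable in $V$. The operation $U$ is computed in $V$.

Let $Q^B$ be the set of items of $B[\kappa]$, preordered by $\preceq$. By (A2), compatibility in $Q^B$ agrees with compatibility as defined in 3.2.

**4.1 Lemma.** *$Q^B$ is forcing equivalent to $\mathrm{Lévy}(\aleph_0,<\kappa)$. So it has the $\kappa$-chain condition, and $V[G]=V[H]$ for some $H\subseteq Q^B$ generic over $V$.*

*Proof.* For $0<\alpha<\kappa$ let $Q_\alpha$ consist of the items of $B[\alpha]$, and let $Q_0$ be trivial.

Consider an item $b(\bar u{}^\frown\bar v)$, with $\bar u$ below $\alpha$ and $\bar v$ at or above $\alpha$. Let $c$ be a projection of $b$ to sort $|\bar u|$. By (A3), every member of $Q_\alpha$ below $c(\bar u)$ is compatible with $b(\bar u{}^\frown\bar v)$. So the $Q_\alpha$ form a continuous chain of complete subforcings, with union $Q^B$.

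Let $\alpha<\beta$. By (A4), a generic filter on $Q_{\beta+1}$ contains $c(\alpha,\beta)$ for some functional $c\in B_2$. No $c$ serves two different $\alpha$'s. So $Q_{\beta+1}$ makes $\beta$ countable.

Choose regular uncountable $\lambda_\xi<\kappa$, for $\xi<\kappa$, with $\lambda_\xi>\alpha_\xi:=\sup_{\eta<\xi}(\lambda_\eta+1)$. After forcing with $Q_{\alpha_\xi}$, the cardinal $\lambda_\xi$ is still uncountable. The quotient $Q_{\alpha_{\xi+1}}/Q_{\alpha_\xi}$ has power $\lambda_\xi$ and makes $\lambda_\xi$ countable. Every such forcing is equivalent to $\mathrm{Lévy}(\aleph_0,\lambda_\xi)$ [J1, Lemma 26.7].

The same holds for the chain $\mathrm{Lévy}(\aleph_0,<\alpha_\xi)$. So we can build an increasing sequence of isomorphisms between the Boolean completions of the members of the two chains. At limit stages, including $\kappa$, the union of the earlier algebras is dense on both sides. $\square_{4.1}$

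**4.2 Definition.** Let $H\subseteq Q^B$ be generic over $V$. Declare $\theta(\bar y)$ true, for $\bar y$ in $B[\kappa]$, if $[Dp\to\theta(\bar y)]$ holds for some $p\in H$.

Restricting conditions shows that each $\theta(\bar y)$ is decided on a dense set. So by (A2) the true formulas form the quantifier free diagram of a structure $N_*$, where $N=N(B,H)$ is a $\tau$-structure of power $\le\kappa$. Write $y^H$ for the element named by $y$.

We have $y^H\ne *$ iff $y\in H$. Moreover, $p$ forces $\theta(\bar y^H)$ iff $[Dp\to\theta(\bar y)]$. Indeed, if the latter fails, then the restriction of $p$ to $\neg\theta(\bar y)$ is a condition forcing the negation.

**4.3 Lemma.** *If $V[H]=V[G]$, then $N(B,H)\models\varphi$ iff $B\models\varphi$, for all sentences $\varphi$ of $\mathcal L(\tau)$.*

*Proof.* For a function $y:[\kappa]^n\to B[\kappa]$ in $V$, let $\hat y(\bar\alpha)=y(\bar\alpha)^H$. This represents an element of $R(N)_n$.

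The relation $[\theta(\hat y_1,\dots,\hat y_k)]$ holds iff, for some $C\in\mu$, some $p\in H$ forces $\theta(y_1(\bar\alpha)^H,\dots,y_k(\bar\alpha)^H)$ for all $\bar\alpha\in[C]^n$. By 4.2 this gives
$$R(N)\models[\theta(\hat y_1,\dots,\hat y_k)]\iff U(B[\kappa])/H\models[\theta(y_1,\dots,y_k)].\tag{1}$$

We next show that the $\hat y$ are dense in $R(N)_n$. Let $p$ force that $\dot f:[\kappa]^n\to N_*$ has positive domain. For $\mu^n$-almost all $\bar\alpha$, some $q_{\bar\alpha}\preceq p$ forces $\dot f(\bar\alpha)=z_{\bar\alpha}^H\ne *$ for a particular $z_{\bar\alpha}$; otherwise $p$ would force the domain to be null. Let $y(\bar\alpha)$ be the restriction of $z_{\bar\alpha}$ to $Dq_{\bar\alpha}$. It is an item with $y(\bar\alpha)\preceq p$, and $\hat y\le\dot f$ is forced.

Suppose that the conditions incompatible with almost all $y(\bar\alpha)$ were dense below $p$. Take a maximal antichain of them below $p$. It has power $<\kappa$, so by $\kappa$-completeness some $y(\bar\alpha)$ is incompatible with all its members, a contradiction. Hence some $p'\preceq p$ has no extension of this kind, and by (1) $p'$ forces that $\hat y$ is an item. Since $p$ was arbitrary, genericity gives the density.

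Let $Y=U(B[\kappa])\circ\Lambda$. Its sort $0$ is $B[\kappa]$, so its conditions form $Q^B$. By the above, $y\mapsto\hat y$ maps $Y/H$ onto a dense substructure of $T(N)$, commuting with shifts and preserving all the relations $[\theta]$ in both directions.

Now suppose $B\models\varphi$. By (A5), $B\models(\varphi^f)^{\mathrm{Id}}$, so $Y\models\varphi^f$ by 2.5. Hence $Y/H\models\varphi$, and $T(N)\models\varphi$ by 3.4(3). The converse follows by considering $\neg\varphi$. $\square_{4.3}$

**4.4 Conclusion.** *In $V[G]$, let $\tau$ be countable and let $\Phi$ be a set of sentences of $\mathcal L(\tau)$. Then $\Phi$ has a model iff $\Sigma_\tau\cup\Phi$ is consistent in first order logic. In that case it has a model of power $\le\aleph_1$. Hence 0.1(1) and 0.1(3) hold.*

*Proof.* One direction is 3.8. For the other, apply 4.1 and 4.3 to a countable model of $\Sigma_\tau\cup\Phi$. For 0.1(3), note that the axioms in 3.7 are effectively enumerated from $\tau$. $\square_{4.4}$

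## §5 Interpolation

**5.1 Theorem.** *In $V[G]$, $\mathcal L$ has the interpolation property.*

*Proof.* Let $\varphi\in\mathcal L(\tau_1)$ and $\psi\in\mathcal L(\tau_2)$, with $\tau_1,\tau_2$ finite, and let $\tau=\tau_1\cap\tau_2$. Assume there is no interpolant. We find a model of $\varphi\wedge\neg\psi$.

By 3.8, no sentence of $\mathcal L(\tau)$ separates the first order theories $\Sigma_{\tau_1}\cup\{\varphi\}$ and $\Sigma_{\tau_2}\cup\{\neg\psi\}$. These sentences are closed under Boolean operations. So by compactness the two theories have models $B^1,B^2$ which satisfy the same sentences of $\mathcal L(\tau)$. We take the pair $(B^1,B^2)$ countable and recursively saturated.

*Step 1: matching the items.* We build two lists $S,S'$ of pairs $(y,z)$, where $y\in B^1$ and $z\in B^2$ are items of the same sort. A pair in $S$ is meant to say $z\le y$, and a pair in $S'$ is meant to say $y\le z$. If $(\bar y,\bar z)$ and $(\bar y',\bar z')$ enumerate the current $S$ and $S'$, we require:

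$(**)$ if $\chi(\bar x;\bar x')$ is a signed $\tau$-formula in which all free occurrences of $\bar x$ are down and all free occurrences of $\bar x'$ are up, then $B^1\models\chi(\bar y;\bar y')$ implies $B^2\models\chi(\bar z;\bar z')$.

This holds for the empty lists. By contraposition it is symmetric under exchanging both $B^1,B^2$ and $S,S'$.

Any item $y\in B^1$ can be given a partner in $S$. The requirements on the partner $z$ form a recursive type over the pair $(B^1,B^2)$. Finitely many of them amount to one formula $\chi$, true of $y$, in which the new variable $x$ is down. Then $\exists x\,\chi$ is signed, so $(**)$ transfers it to $B^2$. Thus the type is finitely satisfiable, and hence realized.

Symmetrically, any item of $B^2$ can be given a partner in $S'$. In $\omega$ steps we do this for all items. As in §4, we may assume that $B^1,B^2,S,S'$ are countable in $V$. Extend both lists to $B^1[\kappa]\times B^2[\kappa]$ by replacing each $(y,z)$ with all the pairs $(y(\bar u),z(\bar u))$.

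Let $(y,z),(y_i,z_i)\in S$ and $(y',z')\in S'$. Applying $(**)$ to atomic and negated atomic formulas gives:

(a) $y\preceq y'$ implies $z\preceq z'$, and $y\le y'$ implies $z\le z'$;

(b) $z'\preceq z$ implies $y'\preceq y$;

(c) $\langle\theta\rangle(y_1,\dots,y_k)$ implies $\langle\theta\rangle(z_1,\dots,z_k)$, for $\theta$ in the vocabulary $\tau$.

*Step 2: one generic for both sides.* Preorder the disjoint union $Q$ of $Q^{B^1}$ and $Q^{B^2}$ by the transitive closure of their orders together with the relations $z\preceq y$ for $(y,z)\in S$ and $y'\preceq z'$ for $(y',z')\in S'$.

By (a) and (b), this adds no new relations within either side. Every item has a partner below it, so both sides are dense in $Q$. By 4.1 there is a generic $H\subseteq Q$ with $V[H]=V[G]$. Each $H_i=H\cap Q^{B^i}$ is generic and generates $V[G]$. Let $N_i=N(B^i,H_i)$. By 4.3, $N_1\models\varphi$ and $N_2\models\neg\psi$.

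*Step 3: the $\tau$-reducts are isomorphic.* We first note:

(d) if $f\in H_1$, then there is $(y,z)\in S$ with $y\le f$ and $z\in H_2$.

Indeed, below any extension of $f$ in $Q$ there is an item $y_0$ of $Q^{B^1}$. Let $y$ be the restriction of $f$ to $Dy_0$, and let $z$ be its partner. So such $z$ are dense below $f$. Symmetrically:

(e) if $g\in H_2$, then there is $(y',z')\in S'$ with $z'\le g$ and $y'\in H_1$.

For $(y,z)\in S$ with $z\in H_2$ (so that $y\in H_1$), put $h(y^{H_1})=z^{H_2}$. By (d), every element of $N_1$ has this form.

Take finitely many such pairs $(y_i,z_i)$, and suppose $N_1\models\theta(\bar y^{H_1})$ with $\theta$ a quantifier free $\tau$-formula. Then $\langle\theta\rangle(\bar y,p)$ holds for some $p\in H_1$. By (d) we may assume that $(p,q)\in S$ for some $q\in H_2$. By (c), $\langle\theta\rangle(\bar z,q)$ holds, so $N_2\models\theta(\bar z^{H_2})$. Thus $h$ is a well defined embedding of $\tau$-structures.

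To see that $h$ is onto, let $g\in H_2$. Choose $(y',z')$ by (e), and then $(y,z)$ by (d) with $f=y'$. By (a), $z\le z'\le g$, so $g^{H_2}=z^{H_2}=h(y^{H_1})$.

Identifying $N_1$ and $N_2$ along $h$ gives a model of $\varphi\wedge\neg\psi$. $\square_{5.1}$

**5.2 Conclusion.** *$\mathcal L$ is closed under substitution. Hence it is regular and extends $\mathcal L(Q_1)$.*

*Proof.* Given $\psi(P)$ and $\chi(\bar x)$, let $\delta(P)$ be $\forall\bar x\,(P\bar x\leftrightarrow\chi(\bar x))$, treating other free variables as constants. An interpolant for $\delta(P)\wedge\psi(P)\models\delta(P')\to\psi(P')$ expresses the result of substituting $\chi$ for $P$. Now use 3.4. $\square_{5.2}$

**5.3 Conclusion.** *If $\kappa$ is measurable, then in $V$ itself there is a regular, recursively axiomatizable logic with interpolation which extends $\mathcal L(Q_\kappa)$ and is compact for theories of power $<\kappa$.*

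*Proof.* Use $\mu^n$ in place of $\mathcal F_n$, and replace (A4) by $\forall x\,([Dx]\vee[\neg Dx])$. Then 3.4(2) expresses $|P|\ge\kappa$. All members of $Q^B$ are now equivalent, so $H=Q^B$ is generic and 4.1 is not needed. The other proofs are unchanged, with $B$ of any power $<\kappa$ in §4. $\square_{5.3}$

**5.4 Concluding Remarks.**

(1) For many-sorted $M$, let each element of $R(M)$ take its values in one sort of $M$. In 5.1 match only the items of the common sorts. These are still $\preceq$-dense, by restriction of an everywhere defined item. So the many-sorted form of interpolation holds as well.

(2) We do not know whether the measurable cardinal is needed for the consistency of 0.1. Nor do we know whether a negative answer to Feferman's question is consistent.
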